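# The topology of opposition in buildings and the finiteness length of Kac–Moody groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the opposite geometry of any automorphism of the building of a simple algebraic group over a large field is sequentially Cohen–Macaulay. The same argument proves Abramenko's 1996 conjecture that the complex opposite a simplex in a sufficiently thick spherical Moufang building is spherical. We then determine the finiteness length of every Kac–Moody group over a large finite field: if the smallest non-spherical subdiagram has $n+1$ nodes, the group is of type $F_{2n-1}$ but not $FP_{2n}$. Over every finite field, we prove the conjecture that Kac–Moody groups which are not 2-spherical are not finitely presented.

## 1. Introduction

For a simplicial complex $K$, let $K^{\langle k\rangle}$ be the subcomplex generated by the simplices with at least $k$ vertices. The complex $K$ is *sequentially Cohen–Macaulay* [BWW] if, for the link $L$ of every simplex (including $L=K$) and every $k\ge1$, the complex $L^{\langle k\rangle}$ is empty or $(k-2)$-connected. If $K$ is also pure, it is *Cohen–Macaulay*. Both terms are meant in this homotopical sense throughout.

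### Opposite geometries

Let $\Delta$ be a thick spherical building of type $(W,S)$ and rank $r=|S|$. Parkinson and Van Maldeghem [PVM] began the systematic study of the opposite geometry of an automorphism $\theta$,
$$\operatorname{Opp}(\theta)=\{\sigma\in\Delta:\ \theta\sigma\text{ is opposite }\sigma\}.$$
Ordered by inclusion, this is a simplicial complex whose vertices are its minimal non-empty members. It has a vertex whenever $\theta\neq1$, by a theorem of Leeb and Abramenko–Brown (see [PVM]).

The main theorem of [PVM] says that $\theta$ is *capped* if $\Delta$ is irreducible of rank at least 3 and has no Fano plane residues. This means that there is a largest type $\operatorname{Typ}(\theta)$ among the types of the simplices of $\operatorname{Opp}(\theta)$. Later work, for example [PVM2], classifies automorphisms by this type.

The motivation in [PVM] comes from Curtis–Phan theory, which needs the topology of $\operatorname{Opp}(\theta)$. To my knowledge, this has been understood only for special involutions. See [Kö] for simple connectivity, and [DKM, KW] for sphericity in types $A$, $B$ and $C$.

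Call $\Delta$ *algebraic over $\mathbb K$* if it is the building of an absolutely simple $\mathbb K$-group of $\mathbb K$-rank at least 2, or a mixed building of type $F_4$ inside the split building over $\mathbb K$. By Tits's classification [Ti2], this includes all finite thick irreducible buildings of rank at least 3. It also includes all thick buildings of types $F_4,E_6,E_7,E_8$, and the exceptional $C_3$ buildings (those with non-Desarguesian planes).

**Theorem A.** *Let $\Delta$ be algebraic over a field $\mathbb K$ which is infinite or has more than $r^2|W|^4$ elements. For every automorphism $\theta\ne1$ of $\Delta$, the complex $\operatorname{Opp}(\theta)$ is sequentially Cohen–Macaulay, and hence is homotopy equivalent to a wedge of spheres. Moreover $\theta$ is capped, and the simplices of type $\operatorname{Typ}(\theta)$ in $\operatorname{Opp}(\theta)$ generate a Cohen–Macaulay complex.*

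In particular, Phan geometries of all types are Cohen–Macaulay over large fields. The word "sequentially" is needed: [PVM, §1] gives a duality of $A_3(\mathbb K)$ whose opposite geometry contains both a chamber and an isolated vertex.

### Abramenko's conjecture

For a simplex $\sigma$, let $\Delta^0(\sigma)$ be the subcomplex generated by the chambers that contain a simplex opposite $\sigma$. Abramenko [Ab, Conjecture 1] conjectured that it is $(r-2)$-connected when $\Delta$ is Moufang and sufficiently thick.

This was known in the classical types [AA, Ab] and in rank 2 [AVM]. Marchionna [Ma] recently proved the analogue in rational homology for finite buildings of all types. The conjecture itself remained open in the exceptional types.

**Theorem B.** *Let $\Delta$ be a spherical building which is finite or Moufang. Suppose every panel has at least $q+1$ chambers, where $q>\frac12r|W|^2$. Then $\Delta^0(\sigma)$ is $(r-2)$-connected for every simplex $\sigma$.*

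### Kac–Moody groups

Now let $W$ be infinite and $S$ finite. A subset of $S$ is *spherical* if it generates a finite group. Let $n+1$ be the least size of a non-spherical subset. Let $M$ be the largest order of a finite standard parabolic subgroup of $W\times W$ of rank at most $2n$.

**Theorem C.** *Let a group $G$ act on a thick locally finite twin building of type $(W,S)$, preserving halves and types. Suppose that it acts transitively, with finite stabilisers, on the pairs $(c_+,c_-)$ of opposite chambers.*

1. *If every panel has at least $q+1$ chambers, where $q>nM^2$, then $G$ is of type $F_{2n-1}$ but not $FP_{2n}$. The stabiliser of a chamber is then of type $F_{n-1}$ but not $FP_n$.*
2. *If $n=1$, then $G$ is not of type $FP_2$, whatever the thickness.*
3. *If $G$ is a split Kac–Moody group over $\mathbb F_{q^2}$ and $q>nM^2$, then its unitary form is of type $F_{n-1}$ but not $FP_n$.*

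**Corollary D.** *Let $G$ be a split Kac–Moody group over $\mathbb F_q$ with infinite Weyl group $W$.*

1. *If the Coxeter diagram has a label $\infty$, then $G$ is not finitely presented. For $q\geq4$, $G$ is finitely presented if and only if there is no such label.*
2. *If $W$ is irreducible and not affine, and $q>10^{38}$, then $G$ has finiteness length exactly $2n-1$. The lengths that occur are precisely $1,3,5,\dots,15$.*

The previous results were as follows.

- For affine Kac–Moody groups, the finiteness length is given for all $q$ by the Rank Theorem [BKW].
- In general, $G$ is finitely presented if $n\ge2$ and $q\ge4$ [AM]. For large $q$, Marchionna [Ma], extending [Ab], proved type $FP_{n-1}$ over $\mathbb Q$, and type $F_{n-1}$ when all spherical subdiagrams are classical.
- Gandini's criterion [Ga] excludes type $FP_{2d}$, where $d$ is the *largest* size of a spherical subset.
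- The first assertion of Corollary D(1) is the conjecture stated by Abramenko and Gates [AG], who proved special cases.
- For chamber stabilisers and unitary forms, under restrictions on the diagram, see [Ab, Mc, Ma] and [DKM, KW] respectively.

The positive results need some thickness hypothesis, since Kac–Moody groups of type $(4,4,4)$ over $\mathbb F_2$ are not finitely presented [Bi]. Our constants are large. In the classical types, those of [Ab] are better, and Theorem A does not recover the cappedness theorem of [PVM] over small fields.

### Method

The main step is Theorem 2.3. We contract a sphere towards a random chamber. The contraction may leave our subcomplex along a small part of the sphere, but contracting the rest moves the sphere into fewer chambers. A minimality argument finishes the proof.

This uses the shelling of buildings [Bj]. It is related to the use of unions of apartments in [vH], and to Gromov's random cones as used in [LMM]. The irreducibility argument for infinite fields is familiar from the study of conjugacy classes and Bruhat cells [CLT]. Filtrations by codistance go back to Abels and Abramenko; see [Ab, DM]. We apply one to both halves of a twin building at once.

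## 2. A connectivity theorem

Every space is $j$-connected for $j\le-2$, and $(-1)$-connected means non-empty. The join of an $i$-connected and a $j$-connected complex is $(i+j+2)$-connected. Standard facts on buildings and twin buildings are taken from [AB]. We regard panels and residues as sets of chambers.

**Lemma 2.1** (cf. [BWW]). *A non-empty finite-dimensional sequentially Cohen–Macaulay complex is homotopy equivalent to a wedge of spheres.*

*Proof.* We treat the $K^{\langle k\rangle}$ by downward induction. The first non-empty one is $(k-1)$-dimensional and $(k-2)$-connected, so it is a wedge of spheres.

For smaller $k$, write $K^{\langle k\rangle}=K^{\langle k+1\rangle}\cup L$ with $\dim L\le k-1$. The inclusion of $L\cap K^{\langle k+1\rangle}$ in the $(k-1)$-connected complex $K^{\langle k+1\rangle}$ is null-homotopic. Hence
$$K^{\langle k\rangle}\simeq K^{\langle k+1\rangle}\vee \big(K^{\langle k\rangle}/K^{\langle k+1\rangle}\big).$$
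The last summand has dimension at most $k-1$ and, as a retract, is $(k-2)$-connected. So it too is a wedge of spheres. ∎

### Labellings

Let $\Delta$ be a thick spherical building of type $(W,S)$ and rank $r\geq 1$, with chamber set $\mathcal C$. Fix a partition $\mathcal O$ of $S$. For $c\in\mathcal C$ and $A\subseteq\mathcal O$, let $c_A$ be the face of $c$ whose type is the union of the members of $A$. These faces form a simplicial complex $\Delta^{\mathcal O}$, in which $c_A$ has $|A|$ vertices. The partition into singletons gives $\Delta$ itself.

A *labelling* is a map $\lambda:\mathcal C\to2^{\mathcal O}$. For $Y\subseteq\mathcal C$, let $K(Y)\subseteq\Delta^{\mathcal O}$ be generated by the simplices $c_{\lambda(c)}$ with $c\in Y$. Put
$$K=K(\mathcal C),\qquad \mathcal C_k=\{c:|\lambda(c)|\ge k\},$$
so that $K^{\langle k\rangle}=K(\mathcal C_k)$.

Let $[a,d]$ be the set of chambers on minimal galleries from $a$ to $d$. It lies in an apartment, so it has at most $|W|$ elements. Say that $a$ *sees* $d$ if $\lambda$ is non-decreasing, under inclusion, along every minimal gallery from $a$ to $d$.

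A *$d$-star* is a finite non-empty set $Y$ of chambers such that every $a\in Y$ sees $d$ and satisfies $[a,d]\subseteq Y$. If $a\in\mathcal C_k$ sees $d$, then $[a,d]$ is a $d$-star contained in $\mathcal C_k$.

**Lemma 2.2.** *If $k\ge1$ and $Y\subseteq\mathcal C_k$ is a $d$-star, then $K(Y)$ is $(k-2)$-connected.*

*Proof.* Add the simplices $c_{\lambda(c)}$, $c\in Y$, in order of non-decreasing distance from $d$. The first is the non-empty simplex $d_{\lambda(d)}$.

For $c\ne d$, let $D\subseteq\mathcal O$ consist of the blocks containing some $s$ for which $c$ is $s$-adjacent to a chamber closer to $d$. Then $D\neq\emptyset$. We claim that, for $A\subseteq\lambda(c)$, the face $c_A$ is already present if and only if $D\not\subseteq A$.

If $D\not\subseteq A$, some neighbour $c'$ of $c$ closer to $d$ has $c'_A=c_A$. Since $c'\in Y$ and $\lambda(c')\supseteq\lambda(c)$, the face is present. If $D\subseteq A$, no neighbour of $c$ in the residue of $c_A$ is closer to $d$. So $c$ is the projection of $d$ on this residue, and all other chambers containing $c_A$ are strictly further from $d$. This proves the claim.

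If $D\not\subseteq\lambda(c)$, nothing is added. If $D\subsetneq\lambda(c)$, the simplex is attached along a cone, and the homotopy type is unchanged. If $D=\lambda(c)$, a cell of dimension at least $k-1$ is attached. Each operation preserves $(k-2)$-connectedness. ∎

Consider the following visibility condition.

**(V)** For every finite non-empty $F\subseteq\mathcal C$ there is a chamber $d$ such that fewer than $|F|/|W|$ members of $F$ fail to see $d$.

**Theorem 2.3.** *If (V) holds, then $K$ is sequentially Cohen–Macaulay and $\lambda$ has a largest value.*

*Proof.* By (V), any two chambers see a common chamber. So any two values of $\lambda$ are contained in a common value, which proves the last assertion.

Let $f:S^j\to K(\mathcal C_k)$ be continuous, with $0\le j\le k-2$. Choose a finite set $F\subseteq\mathcal C_k$ of least size such that $f$ is homotopic in $K(\mathcal C_k)$ to a map into $K(F)$. Take $d$ as in (V), and let $F_1$ be the set of members of $F$ that do not see $d$. Then
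$$Y=\bigcup_{a\in F\setminus F_1}[a,d]$$
is a $d$-star in $\mathcal C_k$. If $F_1=\emptyset$, then $K(F)\subseteq K(Y)$, and $f$ is null-homotopic by Lemma 2.2.

Suppose $F_1\ne\emptyset$, and put
$$Y'=Y\cap\bigcup_{b\in F_1}[b,d],\qquad F'=F_1\cup Y'\subseteq\mathcal C_k.$$
Then $Y'$ is a $d$-star, and $|F'|\le|W||F_1|<|F|$. We have $K(F)\subseteq K(Y)\cup K(F')$. We claim that
$$K(Y)\cap K(F')=K(Y').\tag{1}$$

It suffices to consider a simplex $\sigma$ of $K(Y)\cap K(F_1)$. Write $\sigma=y_A=b_A$, with $y\in Y$, $b\in F_1$ and $A\subseteq\lambda(y)$. Let $p$ be the projection of $d$ on the residue of $\sigma$. The gate property gives $p\in[y,d]\cap[b,d]\subseteq Y'$. Since $y$ sees $d$, we have $A\subseteq\lambda(p)$. Thus $\sigma=p_A\in K(Y')$, proving (1).

Both $K(Y)$ and $K(Y')$ are $(k-2)$-connected, so the pair $(K(Y),K(Y'))$ is $(k-2)$-connected. The $(k-2)$-skeleton of $K(Y)$ can therefore be deformed within $K(Y)$ into $K(Y')$, keeping $K(Y')$ fixed. By (1), this deformation extends by the identity on $K(F')$. After cellular approximation, it carries $f$ into $K(F')$. This contradicts the minimality of $F$. Hence $K^{\langle k\rangle}$ is empty or $(k-2)$-connected.

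Finally, let $\sigma=c_A\in K$ with $A\neq\mathcal O$, and let $R$ be its residue. The link of $\sigma$ in $K$ is the complex defined in the building $R$ by the labelling
$$\lambda'(x)=\begin{cases}\lambda(x)\setminus A&\text{if }A\subseteq\lambda(x),\\ \emptyset&\text{otherwise.}\end{cases}$$
If $a\in R$ sees $d$ for $\lambda$, the gate property shows that $a$ sees $\operatorname{proj}_Rd$ for $\lambda'$. The Weyl group of $R$ has order at most $|W|$, so $\lambda'$ satisfies (V). The argument above therefore applies to every link. ∎

### Finite buildings

For finite $\Delta$, call $\lambda$ *$\varepsilon$-stable* if, for every panel $P$ and every $c\in P$, at most $\varepsilon(|P|-1)$ chambers $c'\in P$ satisfy $\lambda(c)\not\subseteq\lambda(c')$.

**Proposition 2.4.** *If $\Delta$ is finite, $\lambda$ is $\varepsilon$-stable and $\varepsilon r|W|^2<2$, then (V) holds.*

*Proof.* Fix $a\in\mathcal C$ and $w\in W$. Choose $d$ uniformly among the chambers with $\delta(a,d)=w$. For each prefix $u$ of a reduced word for $w$, let $d_u$ be the unique chamber of $[a,d]$ with $\delta(a,d_u)=u$. Every step of a minimal gallery from $a$ to $d$ has the form $(d_u,d_{us})$ with $\ell(us)>\ell(u)$. There are at most $r|W|/2$ such pairs $(u,s)$.

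Fix one, and choose a reduced word for $w$ that begins with a word for $u$ followed by $s$. The chambers $d$ correspond bijectively to the galleries of this type starting at $a$. In a thick spherical building, panels of the same type have equal size. So, given $d_u$, the chamber $d_{us}$ is uniform among the other chambers of its $s$-panel. Hence $\lambda(d_u)\not\subseteq\lambda(d_{us})$ has probability at most $\varepsilon$, and
$$\Pr(a\text{ does not see }d)\le\varepsilon r|W|/2<1/|W|.\tag{2}$$

This holds for every $w$, so it also holds when $d$ is uniform in $\mathcal C$. The expected number of members of $F$ that fail to see $d$ is then less than $|F|/|W|$. ∎

For $X\subseteq\mathcal C$, the *indicator labelling* uses the partition into singletons, with $\lambda=\mathcal O$ on $X$ and $\lambda=\emptyset$ elsewhere. Its complex $K$ is the subcomplex of $\Delta$ generated by $X$.

**Corollary 2.5.** *Let $\Delta$ be finite and $\emptyset\ne X\subseteq\mathcal C$. Suppose $|P\setminus X|\le\varepsilon(|P|-1)$ for every panel $P$ meeting $X$, where $\varepsilon r|W|^2<2$. Then the complex generated by $X$ is Cohen–Macaulay and has $\widetilde H_{r-1}\ne0$.*

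*Proof.* The indicator labelling is $\varepsilon$-stable, which gives the first assertion. Applying (2) with $a\in X$ and $w$ the longest element $w_0$ gives an apartment $[a,d]\subseteq X$. Its fundamental cycle is non-zero in top homology. ∎

### Infinite algebraic buildings

Let $\Delta$ be algebraic over an infinite field $\mathbb K$. Let $\mathbf G$ be the corresponding adjoint group, which is split $F_4$ in the mixed case. The chambers are $\mathbb K$-points of the variety $\mathcal B=\mathbf G/\mathbf P$, where $\mathbf P$ is a minimal parabolic $\mathbb K$-subgroup.

Given $\theta\in\operatorname{Aut}\Delta$, the *$\theta$-topology* on $\mathcal C$ is induced from the Zariski topology by
$$\mathcal C\to\mathcal B\times\mathcal B,\qquad c\mapsto(c,\theta c).$$
It is Noetherian. We do not assume that $\theta$ is a morphism.

**Proposition 2.6.** *If $\{c:O\in\lambda(c)\}$ is open in the $\theta$-topology for every $O\in\mathcal O$, then (V) holds.*

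*Proof.* The group $\Gamma\le\mathbf G(\mathbb K)$ generated by the root groups of $\Delta$ is chamber-transitive and normal in $\operatorname{Aut}\Delta$. It is infinite and simple [Ti1, Ti2]. We need three observations.

(i) *The space $\mathcal C$ is irreducible.* Embed $\Gamma$ in $\mathbf G\times\mathbf G$ by $g\mapsto(g,\theta g\theta^{-1})$. It has no proper subgroup of finite index, so its Zariski closure is connected, hence irreducible. The image of $\mathcal C$ in $\mathcal B\times\mathcal B$ is one $\Gamma$-orbit.

(ii) *No panel has an isolated point.* The stabiliser of a panel in $\Gamma$ acts on it transitively by homeomorphisms. An isolated point would make the panel discrete, which is impossible for an infinite Noetherian space.

(iii) *The set $a^{\rm op}$ of chambers opposite $a$ is open, and each map $d\mapsto d_u$ is continuous on it.* Here $u\in W$, and $d_u\in[a,d]$ is again defined by $\delta(a,d_u)=u$. Fix $e\in a^{\rm op}$. The map $v\mapsto ve$ identifies the unipotent radical of the stabiliser of $a$ with an open subvariety of $\mathcal B$, and $(ve)_u=ve_u$. So $d\mapsto d_u$ is the restriction of a morphism. Applying this with base chamber $\theta a$ shows that $\theta d\mapsto\theta(d_u)$ is also the restriction of a morphism. This proves (iii).

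Fix $a$. The finitely many sets $\{d\in a^{\rm op}:O\in\lambda(d_u)\}$, for $u\in W$ and $O\in\mathcal O$, are open. Let $\Omega_a$ be the intersection of $a^{\rm op}$ with those that are non-empty. It is non-empty and open by (i). Every chamber at Weyl distance $u$ from $a$ has the form $d_u$ for some $d\in a^{\rm op}$. Hence, for $d\in\Omega_a$,
$$\lambda(d_u)=\Lambda_u:=\bigcup_{\delta(a,c)=u}\lambda(c).$$

Suppose $\ell(us)>\ell(u)$, $\delta(a,c)=u$ and $O\in\lambda(c)$. By (ii), another chamber $c'$ in the $s$-panel of $c$ has $O\in\lambda(c')$, and $\delta(a,c')=us$. Thus $\Lambda_u\subseteq\Lambda_{us}$, and $a$ sees every $d\in\Omega_a$. By (i), any finitely many of the sets $\Omega_a$ have a common point. ∎

## 3. Proofs of Theorems A and B

### Proof of Theorem A

Write $\theta$ also for the induced permutation of $S$. Let $\mathcal O$ be the set of orbits of $s\mapsto w_0\theta(s)w_0$. The type of any simplex in $\operatorname{Opp}(\theta)$ is a union of such orbits.

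If $J$ is such a union, then $\theta(J)=w_0Jw_0$. The face of type $J$ of a chamber $c$ is therefore opposite its image exactly when
$$\delta(c,\theta c)\in W_{S\setminus J}\,w_0.$$
Put
$$\lambda(c)=\{O\in\mathcal O:\delta(c,\theta c)\in W_{S\setminus O}\,w_0\}.$$
Since $W_{S\setminus J}=\bigcap_{O\subseteq J}W_{S\setminus O}$, the complex $K$ of this labelling is $\operatorname{Opp}(\theta)$. By Theorem 2.3 and Lemma 2.1, it suffices to prove (V). Indeed, the largest value of $\lambda$ then gives $\operatorname{Typ}(\theta)$, and the top-dimensional simplices of a sequentially Cohen–Macaulay complex generate a Cohen–Macaulay complex.

If $\mathbb K$ is infinite, Proposition 2.6 applies, because opposition of parabolic subgroups is a Zariski open condition.

Let $\mathbb K=\mathbb F_q$. By Proposition 2.4, it suffices to show that $\lambda$ is $(2/\sqrt q)$-stable. Each set $W_{S\setminus O}w_0$ is upward closed in the Bruhat order. So it is enough to prove the following.

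*On every panel $P$, the function $c\mapsto\delta(c,\theta c)$ has a largest value in the Bruhat order, and takes it on all but at most $2(|P|-1)/\sqrt q$ chambers.*

Let $P$ be an $s$-panel, put $t=\theta(s)$, and let $u$ be the shortest Weyl distance from $P$ to $\theta P$.

If $su\ne ut$, each of the two panels projects to a single chamber of the other. Then $\delta(c,\theta c)=sut$, the largest element of $\langle s\rangle u\langle t\rangle$, with at most two exceptions.

If $su=ut$, the panels are parallel, and $\varphi=\operatorname{proj}_P\circ\,\theta$ is a permutation of $P$. The value $\delta(c,\theta c)$ is $u$ at the fixed points of $\varphi$ and $su$ elsewhere. If $\varphi=1$, the function is constant. So assume $\varphi\ne1$. We bound its number of fixed points.

Let $L_P$ be the group induced on $P$ by two opposite root groups whose wall contains $P$. It does not depend on the choice of the roots. The automorphism $\theta$ carries $L_P$ to $L_{\theta P}$. The parallel panels $P$ and $\theta P$ lie on a common wall of an apartment. The two root groups of this wall stabilise both panels, so they commute with the projection between them. Hence $\varphi$ normalises $L_P$.

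Now $L_P$ is either $\mathrm{PSL}_2(q^e)$ on the projective line, with $e\le3$, or $\mathrm{PSU}_3(q)$ on the $q^3+1$ isotropic points of $\mathrm{PG}(2,q^2)$. Its normaliser in $\operatorname{Sym}(P)$ is $\mathrm{P\Gamma L}_2(q^e)$ or $\mathrm{P\Gamma U}_3(q)$, respectively.

In the first case, an element with three fixed points is conjugate to a field automorphism. So $\varphi$ has at most $q^{e/2}+1$ fixed points. In the second case, $\varphi$ is induced by a non-trivial collineation of $\mathrm{PG}(2,q^2)$, which has at most $q^2+q+1$ fixed points. Both bounds are at most $2(|P|-1)/\sqrt q$. ∎

### Proof of Theorem B

Let $X$ be the set of chambers of $\Delta^0(\sigma)$. Each $c\in X$ is opposite some chamber $e$ containing $\sigma$. In any panel through $c$, all but one chamber are opposite $e$, and so belong to $X$. If $\Delta$ is finite, Corollary 2.5 therefore applies with $\varepsilon=1/q$.

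If $\Delta$ is infinite and algebraic, then $X$ is Zariski open. Apply Proposition 2.6, with $\theta=1$, and Theorem 2.3 to its indicator labelling.

In general, $\Delta^0(\sigma)$ is the join of the corresponding complexes in the irreducible factors. So it remains to consider infinite irreducible Moufang buildings that are not algebraic. These cases are already known.

Rank 1 is trivial. In rank 2, the complex opposite a chamber is connected by [AVM]. The case of a vertex $\sigma$ follows: given a chamber $e\supseteq\sigma$, every vertex opposite $\sigma$ lies in a chamber opposite $e$.

In rank at least 3, Tits's classification leaves only types $A_r$, $C_r$ and $D_r$, excluding the exceptional $C_3$ buildings. For these, [Ab, Theorem B] gives $(r-2)$-connectedness whenever $q\ge2^{2r-1}$. Our hypothesis implies this, since $|W|\ge2^r$. ∎

## 4. Height functions and finiteness length

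Let $\mathfrak B$ be a thick locally finite building whose Coxeter system is a direct product, with finite generating set $T=S_1\sqcup\dots\sqcup S_m$. Let $n\ge1$, and assume that every subset of each $S_i$ with at most $n$ elements is spherical. Put $N=mn$. Write $R_J(c)$ for the residue of type $J$ containing $c$.

Let $h$ be a function from the chambers to $\mathbb Z_{\ge0}$. For any residue $R$, put $h(R)=\min_{c\in R}h(c)$. Define
$$D(c)=\{t\in T:h(R_{\{t\}}(c))<h(c)\}.$$
For a spherical residue $R$, let $X(R)$ be the subcomplex of the spherical building $R$ generated by the chambers of height $h(R)$. It is empty when $R$ has rank 0. Consider these conditions.

- **(H1)** If $J\subseteq T$ and $J\cap D(c)=\emptyset$, then $h(R_J(c))=h(c)$.
- **(H2)** If $h(c)>0$, then $D(c)$ meets every $S_i$.
- **(H3)** For every spherical residue $R$ of rank $j$, with $1\le j\le N$, the complex $X(R)$ is $(j-2)$-connected and has $\widetilde H_{j-1}\ne0$.
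- **(H4)** There is a residue $Q$ of type $I=I_1\sqcup\dots\sqcup I_m$, with each $I_i\subseteq S_i$ non-spherical of size $n+1$, such that $h$ is unbounded on $Q$ and $D(c)\subseteq I$ for all $c\in Q$.

**Theorem 4.1.** *Let a group $\Gamma$ act on $\mathfrak B$, preserving types and $h$, with finite chamber stabilisers and finitely many orbits on $h^{-1}(0)$. Assume (H1) and (H2).*

*(a) If (H3) holds, then $\Gamma$ is of type $F_{N-1}$.*

*(b) If (H4) holds, and (H3) holds for the residues contained in $Q$, then $\Gamma$ is not of type $FP_N$.*

*Proof.* Let $Z$ be the order complex of the poset of spherical residues. It is contractible [Da, Chapter 18]. Let $Z_k$ be the full subcomplex on the residues of height at most $k$. By (H2), a chamber of height at most $k$ is within distance $k$ of $h^{-1}(0)$. Local finiteness then shows that $\Gamma$ acts cocompactly on each $Z_k$. All cell stabilisers are finite.

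We use two criteria from [Br]. First, a group acting cocompactly with finite stabilisers on an $(N-2)$-connected complex is of type $F_{N-1}$. Second, if $\Gamma$ is of type $FP_N$, then $\widetilde H_{N-1}(Z_0)\to\widetilde H_{N-1}(Z_k)$ is zero for all large $k$.

**(a)** Let $Z'\subseteq Z$ be the full subcomplex on the residues of rank at most $N$. We recover $Z$ by adding the other residues in order of rank. Adding a residue of rank $j>N$ cones off a spherical building of rank $j$, which is $(j-2)$-connected by the Solomon–Tits theorem. Hence $Z'$ is $(N-1)$-connected.

Now build $Z'$ from $Z'\cap Z_0$ by adding residues in lexicographic order of the pair (height, rank). Distinct residues with the same pair are incomparable. Adding $R$ cones off its *descending link*, which is spanned by the earlier residues comparable with $R$.

*Claim. Every residue of positive height has $(N-2)$-connected descending link.*

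Let $R$ have type $J$. Put $j=|J|$ and $j_i=|J\cap S_i|$, and choose $c\in R$ with $h(c)=h(R)$. Then $D(c)\cap J=\emptyset$. The descending link is the join of a lower and an upper part.

The lower part consists of the proper subresidues of height $h(R)$. It is the barycentric subdivision of $X(R)$, so it is $(j-2)$-connected.

The upper part consists of the residues in $Z'$ that contain $R$ and have smaller height. By (H1), these are the $R_{J\cup U}(c)$ for which
$$U\subseteq T\setminus J,\qquad J\cup U\text{ is spherical},\qquad |U|\le N-j,\qquad U\cap D(c)\ne\emptyset.$$
The map $U\mapsto U\cap D(c)$ is an order-preserving, decreasing self-map of this poset. It is therefore a homotopy equivalence onto its image. That image is the face poset of the $(N-j-1)$-skeleton of $L_1*\dots*L_m$, where
$$L_i=\{U\subseteq D(c)\cap S_i:\ (J\cap S_i)\cup U\text{ is spherical}\}.\tag{3}$$

The set $D(c)\cap S_i$ is non-empty by (H2), and $L_i$ contains all its subsets of size at most $n-j_i$. So $L_i$ is $(n-j_i-2)$-connected; this is vacuous if $j_i\ge n$. The join of the $L_i$, and hence its $(N-j-1)$-skeleton, is $(N-j-2)$-connected. Joining with the lower part proves the claim.

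It follows that the pair $(Z',Z'\cap Z_0)$ is $(N-1)$-connected. Thus the cocompact complex $Z'\cap Z_0$ is $(N-2)$-connected, proving (a).

**(b)** Let $Y\subseteq Z$ be the full subcomplex on the spherical residues contained in $Q$, and put $Y_0=Y\cap Z_0$. A subset of $I$ is spherical exactly when it contains no $I_i$. So these residues have rank at most $N$, and $\dim Y=N$. Since $D(c)\subseteq I$ on $Q$, the function $h|_Q$ satisfies (H1)–(H3) in the building $Q$. The claim therefore applies to descending links in $Y$.

Choose $c\in Q$ of height $k>0$. By (H4), $k$ can be arbitrarily large. The residue $R=R_{I\setminus D(c)}(c)$ is spherical by (H2) and has height $k$ by (H1). For this residue, $L_i$ in (3) is the boundary of the simplex on $D(c)\cap S_i$. So the descending link of $R$ in $Y$ is homotopy equivalent to $X(R)*S^{N-j-1}$, where $j$ is the rank of $R$. By (H3), or directly if $j=0$, it supports a non-zero reduced $(N-1)$-cycle $z$.

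Let $Y'\subseteq Y$ be spanned by the residues earlier than $R$. The claim gives $H_{N-1}(Y',Y_0)=0$. Hence we can subtract from the cone $R*z$ an $N$-chain in $Y'$ to obtain an $N$-chain $x$ with $\partial x$ supported in $Y_0$. Some simplex of $x$ has $R$ as a vertex. This simplex is a flag of $N+1$ residues, so its least member is a chamber $c'\in R$. In particular $h(c')\ge k$.

We show that $\partial x$ does not bound in $Z_{k-1}$. Let $E$ be the order complex of all residues of $\mathfrak B$ whose type contains $T\setminus I$ and contains no $I_i$. These residues need not be spherical, but $\dim E=N$. The order-preserving map
$$\psi:\ R_J(e)\longmapsto R_{J\cup(T\setminus I)}(e)$$
defines a simplicial map $Z\to E$ with three properties:

- it does not increase the height of any vertex;
- it is injective on $Y$, because $\psi(R')\cap Q=R'$ for $R'\subseteq Q$;
- $h(\psi(c'))=h(c')\ge k$, by (H1) and $D(c')\subseteq I$.

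Suppose $\partial x=\partial x'$ for a chain $x'$ in $Z_{k-1}$. Since $Z$ is contractible, $x-x'$ is a boundary. Since $E$ has no $(N+1)$-simplices, it follows that $\psi_*x=\psi_*x'$ as chains. The support of $\psi_*x$ contains the vertex $\psi(c')$, of height at least $k$. Every vertex in the support of $\psi_*x'$ has height less than $k$. This is a contradiction.

Thus $\widetilde H_{N-1}(Z_0)\to\widetilde H_{N-1}(Z_{k-1})$ is non-zero for arbitrarily large $k$, and $\Gamma$ is not of type $FP_N$. ∎

Corollary 2.5, applied to the chambers of least height in each residue, gives a criterion for (H3).

**Lemma 4.2.** *Suppose every panel $P$ has at most $\varepsilon(|P|-1)$ chambers of height greater than $h(P)$. If $\varepsilon|J||W_J|^2<2$ for all spherical $J\subseteq T$ with $|J|\le N$, then (H3) holds.* ∎

## 5. Proofs of Theorem C and Corollary D

Let $(\Delta_+,\Delta_-,\delta^*)$ be the twin building. We use the following standard facts [AB, §5.8]. For a fixed chamber $d$, the function $\delta^*(\cdot,d)$ takes two values $w,sw$ on each $s$-panel of the other half, and takes the longer value exactly once. The symmetric statement holds in the second variable. On a pair of residues of types $J,J'$, the values of $\delta^*$ form a double coset $W_JwW_{J'}$.

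Recall also that an element with no left descent in $J$ and no right descent in $J'$ is the shortest element of its $(W_J,W_{J'})$-double coset.

By local finiteness, the stabiliser in $G$ of any pair in $\Delta_+\times\Delta_-$ is commensurable with that of an opposite pair, so it is finite. Fix opposite chambers $c_+,c_-$ and a non-spherical subset $I_0\subseteq S$ of size $n+1$.

### Part (1)

Take $\mathfrak B=\Delta_+\times\Delta_-$, $m=2$ and
$$h(c,d)=\ell(\delta^*(c,d)).$$
Then $D(c,d)$ is the disjoint union of the left and right descent sets of $\delta^*(c,d)$. Condition (H1) follows from the facts on double cosets. Condition (H2) holds because every non-identity element has both a left and a right descent.

For (H4), take $Q=R_{I_0}(c_+)\times R_{I_0}(c_-)$. The values of $\delta^*$ on $Q$ form the infinite group $W_{I_0}$, whose elements have all their descents in $I_0$.

Every panel of $\mathfrak B$ has exactly one chamber of non-minimal height. Since $2nM^2/q<2$, Lemma 4.2 gives (H3) with $\varepsilon=1/q$. Finally, $G$ is transitive on $h^{-1}(0)$. Theorem 4.1 applies with $N=2n$.

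For the stabiliser of $c_-$, take $\mathfrak B=\Delta_+$, $m=1$, $h(c)=\ell(\delta^*(c,c_-))$ and $Q=R_{I_0}(c_+)$. The same verifications apply, now with $N=n$. The other half is symmetric. ∎

### Part (2)

Use $\mathfrak B=\Delta_+\times\Delta_-$, with $h$ and $Q$ as above. Conditions (H1), (H2) and (H4) did not use the bound on $q$. By Theorem 4.1(b), it remains to check (H3) inside $Q$. Since $n=1$, a spherical residue $R\subseteq Q$ of positive rank is a panel or a product of two panels.

If $R$ is a panel, then $X(R)$ consists of at least two points.

If $R$ is a product of two panels, it is a finite complete bipartite graph with at least three vertices on each side. At each vertex of $X(R)$, all but one of the edges of $R$ belong to $X(R)$. So two vertices of $X(R)$ on the same side have a common neighbour, and $X(R)$ is connected. Every vertex has degree at least two, so $X(R)$ contains a cycle. This proves (H3) inside $Q$. ∎

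### Part (3)

Let $\theta$ be the composite of the Chevalley involution and the field involution of $\mathbb F_{q^2}$. The unitary form is the fixed group $G^\theta$. The involution $\theta$ exchanges the standard Borel subgroups $B_\pm=HU_\pm$, where $H$ is the finite torus. It therefore exchanges the halves of the twin building, preserving types and codistance. Take $c_\pm=B_\pm$, and put
$$\mathfrak B=\Delta_+,\qquad m=1,\qquad w(c)=\delta^*(c,\theta c),\qquad h(c)=\ell(w(c)).$$
Applying $\theta$ shows that $w(c)=w(c)^{-1}$.

*The action.* An element of $G^\theta$ fixing $c$ also fixes $\theta c$, so chamber stabilisers are finite. If $h(gB_+)=0$, then $\tau=g^{-1}\theta(g)$ has a unique factorisation $\tau=v_+tv_-$ in $U_+HU_-$. The identity $\theta(\tau)=\tau^{-1}$ forces $v_-=\theta(v_+)^{-1}$. Replacing $g$ by $gv_+$, we may assume $\tau\in H$. Elements $g$ with the same $\tau$ lie in the same coset $G^\theta g$. So there are at most $|H|$ orbits on $h^{-1}(0)$.

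*Heights on a panel.* Let $P$ be an $s$-panel, and let $u$ be the shortest value of $\delta^*$ on $P\times\theta P$. Then $u=u^{-1}$.

If $su\ne us$, there are $x\in P$ and $y\in\theta P$ such that $\delta^*(c,d)=u$ exactly when $c\ne x$ and $d\ne y$. By symmetry $y=\theta x$. So exactly one chamber of $P$ has $w(c)\ne u$.

If $su=us$, the pairs at codistance $su$ form the graph of a bijection $\theta P\to P$, the projection. Its composite $\varphi$ with $\theta$ satisfies $\varphi^2=1$, by symmetry, and $w(c)\neq u$ exactly at the fixed points of $\varphi$.

Both panels are projective lines over $\mathbb F_{q^2}$. The projection is linear, because it commutes with the action of $\mathrm{SL}_2(\mathbb F_{q^2})$ belonging to a wall through both panels. The map $\theta$ is semilinear for the field involution. By Hilbert's Theorem 90 and surjectivity of the norm, $\varphi$ is conjugate to the field involution. It thus has exactly $q+1$ fixed points.

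In both cases, at least one and at most $q+1$ of the $q^2+1$ chambers of $P$ have height greater than $h(P)=\ell(u)$.

*The conditions.* It follows that $s\in D(c)$ exactly when $w(c)\neq u$. Since $w(c)=w(c)^{-1}$, this says that $D(c)$ is the common left and right descent set of $w(c)$. Conditions (H1) and (H2) follow as in Part (1). Lemma 4.2 gives (H3), with $\varepsilon=(q+1)/q^2\le2/q$ and $N=n$.

On $Q=R_{I_0}(c_+)$ we have $w(c)\in W_{I_0}$, so $D(c)\subseteq I_0$. Descent sets are spherical, so each $c\in Q$ has some $s\in I_0\setminus D(c)$. The $s$-panel of $c$ then contains a chamber of greater height. Thus $h$ is unbounded on $Q$, proving (H4). Theorem 4.1 completes the proof. ∎

### Proof of Corollary D

A split Kac–Moody group over $\mathbb F_q$ acts on its twin building as required in Theorem C, and all panels have $q+1$ chambers. Part (1) follows from Theorem C(2) and the finite presentability theorem of [AM].

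For (2), suppose the diagram is connected and $n\ge9$. Then it has at least ten nodes, and each connected subdiagram with nine nodes is $A_9$, $B_9$ or $D_9$. The diagram is therefore a simply laced cycle, or a path whose ends may carry a fork or a label 4. All these diagrams are spherical or affine. So under the hypotheses of (2) we have $n\le8$.

From the list of orders, a finite Weyl group of rank $j\le16$ has order at most $14^j$. Hence $nM^2\le8\cdot14^{32}<10^{38}$, and Theorem C(1) applies.

Every value of $n$ from 1 to 8 occurs. For $n=1$, take a triangle with all labels $\infty$. For $2\le n\le7$, take a simply laced cycle on $n+1$ nodes with one pendant node. For $n=8$, take $E_{10}$. ∎
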